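\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand\ideal[1]{\langle #1 \rangle}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Stanley's conjecture fails for balls]{Stanley's conjecture on $k$-fold acyclic complexes fails for balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stanley conjectured that a $k$-fold acyclic complex splits into rank $k$ boolean intervals whose minimal faces form a subcomplex, and Doolittle and Goeckner found a counterexample. For every $d\ge3$ we construct a $(d-1)$-fold acyclic $d$-ball with no such decomposition of any rank greater than $1$. Both the acyclicity and the rank are best possible. We also show that the conjecture fails for balls when the subcomplex condition is dropped, by an amount linear in $k$. The latter construction gives non-partitionable balls and spheres in every dimension $d\ge3$.
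\end{abstract}

\maketitle

\section{Introduction}

Topological hypotheses on a simplicial complex constrain its face numbers, and one hopes to explain such constraints by cutting the face poset into simple pieces. The model is a theorem of Stanley. Call a decomposition of a complex into boolean intervals \emph{closed} if the minimal faces of the intervals form a subcomplex.

\begin{theorem}[{\cite[Theorem 1.2]{St93}}]\label{thm:stanley}
A complex that is acyclic over a field has a closed decomposition into intervals of rank $1$.
\end{theorem}

Stanley expected that more acyclicity would give larger intervals.

\begin{definition}
A complex is \emph{$k$-fold acyclic} over a field if every face with fewer than $k$ vertices has an acyclic link.
\end{definition}

\begin{conjecture}[{\cite[Conjecture 2.4]{St93}}]\label{conj}
A $k$-fold acyclic complex has a closed decomposition into intervals of rank $k$.
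\end{conjecture}

Doolittle and Goeckner \cite{DG} disproved this with a $2$-fold acyclic $3$-dimensional complex on $20$ vertices that has no rank $2$ decomposition, closed or not. Its iterated cones are counterexamples for larger $k$. They also proved the conjecture when $k$ equals the dimension \cite[Corollary 5.6]{DG}. Their counterexamples miss by only one rank, since Theorem~\ref{thm:stanley} gives them closed decompositions of rank $k-1$, and they are not manifolds. Doolittle and Goeckner asked how small a counterexample can be, whether a $d$-dimensional one can embed in $\Rr^d$, and whether the conjecture holds for balls, with or without closedness \cite[Questions 1--3]{DG}.

We show that no amount of acyclicity improves the rank in Theorem~\ref{thm:stanley}, even for balls. For each $d\ge3$, Theorem~\ref{thm:closed} provides a $(d-1)$-fold acyclic $d$-ball, every closed decomposition of which has an interval of rank at most $1$. This one ball refutes Conjecture~\ref{conj} for all $2\le k<d$, which is the whole range left by the positive results above. For $d=3$ it has $9$ vertices.

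A different construction handles decompositions that need not be closed. By Theorem~\ref{thm:arbitrary}, for $k<d<2k$ there is a $k$-fold acyclic $d$-ball with no rank $k$ decomposition at all. Moreover, for every $k\ge2$ there is a $k$-fold acyclic ball in which every decomposition has an interval of rank less than $k-k/450$. These results answer Question~3 of \cite{DG}, and Question~2 for piecewise linear embeddings.

The second construction also bears on partitionability. Duval, Goeckner, Klivans and Martin \cite{DGKM} found a non-partitionable Cohen--Macaulay complex, and Juhnke-Kubitzke and Venturello \cite{JV} found a balanced one. Whether every ball is partitionable is asked in \cite[Section 4]{DGKM}, and the question for Gorenstein* complexes is recorded as open in \cite[Section 5]{CGS}. Theorem~\ref{thm:spheres} answers both in the negative.

Section~\ref{sec:prelim} fixes terminology. Section~\ref{sec:closed} treats closed decompositions, and Section~\ref{sec:arbitrary}, which is independent of it, treats arbitrary ones. Section~\ref{sec:part} contains the applications to partitionability and Stanley depth, and Section~\ref{sec:open} lists what remains open.

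\section{Preliminaries}\label{sec:prelim}

Complexes are finite and contain the empty face. We write $\ideal{F_1,\dots,F_L}$ for the complex with facets $F_1,\dots,F_L$, and $f_i$ for the number of $i$-dimensional faces. Juxtaposition denotes union, so $xF=\{x\}\cup F$. A \emph{ridge} of a pure complex is a face of codimension one. A \emph{missing triangle} is a non-face with three vertices, any two of which form an edge. Joins are denoted by $\star$, and $x\star\Delta$ is the cone with apex $x$.

For faces $\sigma\subseteq\tau$, the \emph{interval} $[\sigma,\tau]$ consists of the faces between them. It has \emph{bottom} $\sigma$, \emph{top} $\tau$ and \emph{rank} $|\tau\setminus\sigma|$. A \emph{decomposition} of $\Delta$ is a partition of its faces into intervals, and it has \emph{rank $k$} if all its intervals do. A pure complex is \emph{partitionable} if it has a decomposition in which every top is a facet.

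Balls and spheres are simplicial and piecewise linear (PL). A face of a ball $\Delta$ is \emph{interior} if it is not in $\partial\Delta$. We use the following standard facts; see \cite{RS} for the PL topology.
\begin{enumerate}
\item[(P1)] The link of a boundary face of a ball is a ball. Hence a ball whose interior faces all have at least $k$ vertices is $k$-fold acyclic over every field.
\item[(P2)] If two $d$-balls intersect in a $(d-1)$-ball lying in the boundary of each, their union is a $d$-ball. Its interior faces are the interior faces of these three balls.
\item[(P3)] Deleting a vertex from a sphere leaves a ball bounded by the link of that vertex.
\item[(P4)] A join of balls is a ball, and a join of spheres is a sphere. The join of a $k$-fold acyclic and an $\ell$-fold acyclic complex is $(k+\ell)$-fold acyclic, because each link in question is a join with an acyclic factor.
\end{enumerate}

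A \emph{stacked ball} is built from a simplex by repeatedly attaching the cone from a new vertex over one boundary ridge. It is a \emph{stacked path} if each facet is attached to the preceding one. The interior faces of a stacked ball are facets or ridges. Its facet-ridge graph is a tree, in which the facets containing a given vertex form a subtree.

\begin{lemma}\label{lem:nonneighbor}
If a stacked ball $W$ has two disjoint facets, then for each vertex $v$ of $W$ there is another vertex $w$ of $W$ with $vw\notin W$.
\end{lemma}

\begin{proof}
Some facet avoids $v$, so there are adjacent facets $vR$ and $wR$ with $w\ne v$. The tree edge joining them separates the facets containing $v$ from those containing $w$.
\end{proof}

\section{Construction}\label{sec:closed}

We first reduce the problem to one about missing triangles. We then give an example in dimension three and raise its dimension and acyclicity together.

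\begin{proposition}\label{prop:obstruction}
Suppose that every edge of $\Delta$ lies in a missing triangle. In any closed decomposition of $\Delta$, the interval containing $\varnothing$ has rank at most $1$.
\end{proposition}

\begin{proof}
Let this interval be $[\varnothing,R]$, and suppose that $R$ contains distinct vertices $a$ and $b$. Neither is a bottom, so by closedness no bottom contains $a$ or $b$. Let $abv$ be a missing triangle. Then $v\notin R$, so the intervals containing $av$ and $bv$ both have bottom $v$. They are therefore the same interval, and its top contains the non-face $abv$, a contradiction.
\end{proof}

Ten-vertex $3$-spheres in which no edge can be contracted go back to Altshuler \cite{Al}. We use one that is easy to check by hand, and do not claim that the sphere itself is new.

\begin{example}\label{ex:nine}
Begin with the join of two $5$-cycles, with vertices $u_i$ and $w_i$ for $i\in\Zz_5$. Perform a bistellar flip on each of the ten triangles
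\[
u_iw_iw_{i+1}\qquad\text{and}\qquad u_iu_{i+1}w_{i+3}.
\]
Each flip replaces the two tetrahedra containing the triangle by three tetrahedra around a new edge. The ten pairs of tetrahedra are disjoint, and the new edges $u_{i-1}u_{i+1}$ and $w_{i+2}w_{i+4}$ are the ten chords of the two cycles. We obtain a $3$-sphere with complete graph and facets
\[
\begin{array}{lll}
u_iu_{i+1}w_{i-1}w_i,\\
u_{i-1}u_iu_{i+1}w_i,& u_{i-1}u_iu_{i+1}w_{i+1},& u_{i-1}u_{i+1}w_iw_{i+1},\\
u_iw_{i+2}w_{i+3}w_{i+4},& u_{i+1}w_{i+2}w_{i+3}w_{i+4},& u_iu_{i+1}w_{i+2}w_{i+4}.
\end{array}
\]
Every edge lies in at least two missing triangles:
\begin{itemize}
\item The edge $u_iu_{i+1}$ lies in $u_iu_{i+1}u_{i+3}$ and $u_iu_{i+1}w_{i+3}$.
\item The edge $w_iw_{i+1}$ lies in $w_iw_{i+1}w_{i+3}$ and $u_iw_iw_{i+1}$.
\item A chord lies in three triangles, and hence in five missing triangles.
\item For the edge $u_iw_j$, note that $u_iu_{i+2}w_j$ is a face only if $j\in\{i+1,i+2\}$, and $u_{i-2}u_iw_j$ only if $j\in\{i-1,i\}$. So one of these is missing. Likewise $u_iw_jw_{j+2}$ requires $i\in\{j-2,j-1\}$ and $u_iw_{j-2}w_j$ requires $i\in\{j-4,j-3\}$, so one of these is missing.
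\end{itemize}
Let $\Delta_9$ be the deletion of $u_0$. By (P3) it is a $3$-ball with no interior vertices, so it is $2$-fold acyclic. It has $9$ vertices and $21$ facets, and each of its edges still lies in a missing triangle.
\end{example}

Coning increases acyclicity, but the edges at the apex lie in no missing triangle. We will repair them by attaching further cones to the boundary, in the spirit of Shemer's sewing construction \cite{Sh}. Call a $d$-ball \emph{thin} if all its interior faces have at least $d-1$ vertices. A thin $d$-ball is $(d-1)$-fold acyclic by (P1).

\begin{lemma}\label{lem:sew}
Let $\Delta$ be a thin $d$-ball, let $W\subseteq\partial\Delta$ be a stacked $(d-1)$-ball, and let $x$ be a new vertex. Then $x\star\Delta$ and $\Delta\cup(x\star W)$ are thin balls in which the missing triangles of $\Delta$ remain missing. If $v,w$ are vertices of $W$ with $vw\in\Delta\setminus W$, then $xvw$ is a missing triangle of $\Delta\cup(x\star W)$.
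\end{lemma}

\begin{proof}
The interior faces of a cone are obtained by adding the apex to the interior faces of the base. Interior faces of $W$ have at least $d-1$ vertices. With (P2), this proves thinness. The claims about missing triangles follow from the definitions.
\end{proof}

\begin{lemma}\label{lem:path}
Let $Z=\ideal{F_1,\dots,F_L}$ be a stacked path of dimension $d\ge3$ with $L\ge2$, and let $A\subset F_1$ and $B\subset F_L$ be boundary ridges of $Z$. Then $\partial Z$ contains a stacked $(d-1)$-ball $Y$ with $A\notin Y$ that contains $B$, some ridge $E\subset F_1$, and every vertex of $F_1$.
\end{lemma}

\begin{proof}
Put $R_j=F_j\cap F_{j+1}$ for $j<L$, and $R_L=B$. Since $|F_1|\ge4$, there are two ridges $E,E'\subset F_1$ other than $A$ and $R_1$. We construct stacked paths $Y_j\subseteq\partial\ideal{F_1,\dots,F_j}$ from $E$ to $R_j$ that do not contain $A$, beginning with $Y_1=\ideal{E,R_1}$.

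Given $Y_j$, let $p$ be the vertex introduced by its last facet $R_j$. Replace this facet by $F_{j+1}\setminus p$, which is attached along the same face $R_j\setminus p$ and introduces the new vertex of $F_{j+1}$. Now $p$ is unused. If $F_{j+1}\setminus p\ne R_{j+1}$, append $R_{j+1}$, which introduces $p$. All facets of the result lie in the $(d-1)$-sphere $\partial\ideal{F_1,\dots,F_{j+1}}$, so no three share a ridge. Thus the result is a stacked path $Y_{j+1}$.

If $Y_L$ contains the vertex $F_1\setminus E$, take $Y=Y_L$. Otherwise attach $E'$ along $E\cap E'$.
\end{proof}

\begin{definition}
A \emph{seed} is a thin ball $\Delta$ together with a stacked path $Z=\ideal{F_1,\dots,F_L}$ of its facets such that
\begin{enumerate}
\item the graph of $\Delta$ is complete, and $Z$ contains every vertex;
\item every edge of $Z$ lies in a missing triangle of $\Delta$; and
\item $F_1\cap F_L=\varnothing$, and $\Delta$ has boundary ridges $A\subset F_1$ and $B\subset F_L$.
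\end{enumerate}
\end{definition}

The ball $\Delta_9$ is a seed, with the path
\[
u_1w_0w_3w_4,\ \ u_2w_0w_3w_4,\ \ u_2u_4w_3w_4,\ \ u_2u_3u_4w_4,\ \ u_2u_3w_1w_4,\ \ u_2u_3w_1w_2
\]
and the ridges $A=u_1w_0w_4$ and $B=u_2w_1w_2$, both of which lie in the link of $u_0$.

\begin{proposition}\label{prop:step}
Suppose there is a seed of dimension $d\ge3$ with $n$ vertices. Then there is a seed of dimension $d+1$ with $n+2$ vertices. There is also a thin $(d+1)$-ball with $n+3$ vertices in which every edge lies in a missing triangle.
\end{proposition}

\begin{proof}
Let $c,x,y$ be new vertices. The stacked $d$-ball $W=Z\cup\ideal{cA}$ lies in $\partial(c\star\Delta)=\Delta\cup(c\star\partial\Delta)$ and contains every vertex of $c\star\Delta$. Hence
\[
\Delta'=(c\star\Delta)\cup(x\star W)
\]
is a thin $(d+1)$-ball with complete graph. By Lemma~\ref{lem:sew}, the edges of $Z$ and the edges of $c\star\Delta$ outside $W$ lie in missing triangles of $\Delta'$. By Lemmas~\ref{lem:nonneighbor} and~\ref{lem:sew}, so do all edges at $x$. The only edges left over are
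\begin{equation}\label{eq:leftover}
cv\qquad(v\in A).
\end{equation}

Take $Y$ and $E$ from Lemma~\ref{lem:path}. Since $A\notin Y$, we have $Y\subseteq\partial W$, and so $x\star Y\subseteq\partial\Delta'$. Also $cB\in\partial\Delta'$. The stacked path $\ideal{xF_1,\dots,xF_L,cF_L}$ contains every vertex of $\Delta'$ and none of the edges \eqref{eq:leftover}. Its end facets are disjoint and contain the boundary ridges $xE$ and $cB$. It therefore makes $\Delta'$ a seed.

Next, $W'=(x\star Y)\cup\ideal{cB}$ is a stacked $d$-ball in $\partial\Delta'$, so $\Delta''=\Delta'\cup(y\star W')$ is thin. Each edge in \eqref{eq:leftover} has both ends in $W'$, and it is not an edge of $W'$ because $A\cap B=\varnothing$. It therefore forms a missing triangle with $y$. Finally, $W'$ has the disjoint facets $xE$ and $cB$, so every edge at $y$ lies in a missing triangle by Lemmas~\ref{lem:nonneighbor} and~\ref{lem:sew}.
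\end{proof}

\begin{theorem}\label{thm:closed}
For every $d\ge3$ there is a $d$-ball with at most $2d+4$ vertices, $(d-1)$-fold acyclic over every field, in which every closed decomposition has an interval of rank at most $1$.
\end{theorem}

\begin{proof}
For $d=3$ take $\Delta_9$. Proposition~\ref{prop:step} gives a seed with $2d+3$ vertices in each dimension $d\ge3$. Hence, for each $d\ge4$, it gives a thin $d$-ball with $2d+4$ vertices in which every edge lies in a missing triangle. Apply Proposition~\ref{prop:obstruction}.
\end{proof}

Together with Theorem~\ref{thm:stanley} and \cite[Corollary 5.6]{DG}, this determines exactly how much of Conjecture~\ref{conj} is true.

\begin{corollary}
Let $1\le k\le d$. The largest $r$ such that every $k$-fold acyclic $d$-dimensional complex has a closed rank $r$ decomposition is $d$ if $k=d$, and is $1$ otherwise. The answer is the same for $d$-balls.
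\end{corollary}

\section{Arbitrary Decompositions}\label{sec:arbitrary}

We now drop closedness. The obstruction in this section involves only the intervals that contain facets.

\begin{definition}
Let $\Delta$ be pure. A \emph{packing} of $\Delta$ is a family of pairwise disjoint intervals $[\sigma_F,F]$, one for each facet $F$. Let $\mu(\Delta)$ be the maximum, over all packings, of the average rank of these intervals.
\end{definition}

\begin{lemma}\label{lem:mu}
Let $\Delta$ and $\Gamma$ be pure, with $\dim\Delta=d$.
\begin{enumerate}
\item Every decomposition of $\Delta$ has an interval of rank at most $\mu(\Delta)$.
\item $\mu(\Delta)\le f_{d-1}/f_d$, with equality if $\Delta$ is partitionable.
\item $\mu(\Delta\star\Gamma)\le\mu(\Delta)+\mu(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every decomposition contains a packing, which gives (1). An interval $[\sigma_F,F]$ of rank $r$ contains exactly $r$ ridges, which gives (2). For (3), write the intervals of a packing of $\Delta\star\Gamma$ as products $I_{F,G}\times J_{F,G}$, where $F$ and $G$ range over the facets of $\Delta$ and $\Gamma$. For fixed $G$, all the $J_{F,G}$ contain $G$, so the $I_{F,G}$ are disjoint and form a packing of $\Delta$. The average rank of the $I_{F,G}$ is thus at most $\mu(\Delta)$. Symmetrically, that of the $J_{F,G}$ is at most $\mu(\Gamma)$.
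\end{proof}

The arguments of \cite{DG,DGKM} glue many copies of a bad relative complex along one subcomplex, which destroys the manifold property. We instead place many bad balls side by side in a manifold with few vertices.

\begin{definition}
Let $\Delta$ be a $3$-manifold in which some edges are \emph{marked}. A \emph{block} is a $3$-ball $G\subseteq\Delta$ with all its vertices in $\partial G$ and the following property: whenever a tetrahedron of $G$ has two triangles in $\partial G$, their common edge is marked.
\end{definition}

\begin{theorem}\label{thm:blocks}
Let $\Delta$ be a $3$-sphere, or a $3$-ball without interior vertices. Suppose that $\Delta$ has $n$ vertices, $m$ tetrahedra, at most $n$ marked edges, and $N$ blocks no two of which share a tetrahedron. Then
\[
\mu(\Delta)\le 2-\frac{N-5n}{2m}.
\]
\end{theorem}

\begin{proof}
Fix a packing. Let $a_r$ be the number of its intervals of rank $r$, and let $u$ be the number of edges that it leaves uncovered. Counting vertices and edges gives
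\begin{equation}\label{eq:counts}
a_3+4a_4\le n,\qquad a_2+3a_3+6a_4+u=f_1.
\end{equation}
By Euler's formula, $f_1=m+n$ for the sphere and $f_1=m+2n-3$ for the ball. Since $m=\sum a_r$, it follows that
\begin{equation}\label{eq:uncovered}
u+a_3+a_4\le 2n+a_0+a_1.
\end{equation}

Consider a block $G$ with $t$ tetrahedra, $s$ interior triangles and $e$ interior edges. Since $\chi(G)-\chi(\partial G)=-1$, we have $s=t+e-1$. Suppose that $\sigma_F$ is an unmarked edge for every tetrahedron $F$ of $G$, and that $j$ of these edges are interior to $G$. Each of these intervals contains two triangles. At least one of them is interior to $G$, and both are if $\sigma_F$ is interior. Thus $t+j\le s$, which says that $j\le e-1$. Any tetrahedron of $\Delta$ containing an interior edge of $G$ belongs to $G$, so some interior edge of $G$ is uncovered.

Every block therefore has a tetrahedron whose interval has rank other than $2$, or a tetrahedron whose interval has a marked bottom, or an uncovered interior edge. Distinct blocks share no interior faces, so \eqref{eq:uncovered} gives
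\[
N\le (a_0+a_1+a_3+a_4)+n+u\le 2(a_0+a_1)+3n.
\]
By this and \eqref{eq:counts}, the sum of the ranks is
\[
2m-2a_0-a_1+a_3+2a_4\le 2m-\frac{N-3n}{2}+n=2m-\frac{N-5n}{2}.\qedhere
\]
\end{proof}

We now need a ball with many more blocks than vertices. Our blocks are made from the complex of \cite[Remark 3.6]{DGKM}, which is also the starting point in \cite{DG}. We relabel its vertices.

\begin{example}\label{ex:sigma}
Let
\begin{align*}
\Sigma&=\ideal{2356,\,1235,\,1356,\,2346,\,2456},\\
\Upsilon&=\ideal{123,\,136,\,346,\,456},\\
\Upsilon'&=\ideal{125,\,156,\,234,\,245}.
\end{align*}
The listed order is a shelling of $\Sigma$, which is a $3$-ball with boundary $\Upsilon\cup\Upsilon'$. The discs $\Upsilon$ and $\Upsilon'$ intersect in their common boundary, the hexagon with vertices $1,\dots,6$ in cyclic order. No tetrahedron of $\Sigma$ contains two triangles of $\Upsilon'$.
\end{example}

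\begin{lemma}\label{lem:surface}
For every prime $q\ge7$ there is a compact connected orientable surface made of $q^2$ hexagons and $6q^2$ triangles, with $12q$ vertices, all on its boundary. Two hexagons share at most one vertex, and each triangle is spanned by a side of a hexagon and a vertex lying in no hexagon. Triangulating the hexagons by diagonals gives a simplicial complex.
\end{lemma}

\begin{proof}
Let $V=\{1,\dots,6\}\times\Zz_q$. For $a\in\Zz_q$ and $1\le b\le q$, let $H_{a,b}$ be the hexagon with vertices $(i,a+ib)$, $i=1,\dots,6$, in cyclic order. Two points of $V$ with different first coordinates lie in exactly one hexagon. For fixed $b$ the hexagons $H_{a,b}$ partition $V$. Let $\pi_b$ be the permutation of $V$ that moves each point one step forward around its hexagon in this partition.

For $v\in V$ define a walk by $v_0=v$ and $v_b=\pi_b(v_{b-1})$ for $1\le b\le q$. Step $b$ adds $b$ to the second coordinate, except that it adds $-5b$ when the first coordinate passes from $6$ to $1$. Hence six consecutive steps, starting from first coordinate $i$ at time $b$, add
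\[
(6b+21)-6(b+7-i)=6i-21\in\{\pm3,\pm9,\pm15\}.
\]
This is nonzero modulo $q$ and independent of $b$, so $v_0,\dots,v_q$ are distinct. For each $v$, add a new vertex $c_v$ and the triangles $c_vv_{b-1}v_b$ for $1\le b\le q$. Each side of each hexagon lies in exactly one of these triangles.

The link of $c_v$ is a path. Now let $w\in V$. For $0\le b\le q$, exactly one walk is at $w$ at time $b$; let $c(b)$ be its cone vertex. The $c(b)$ are distinct, since no walk repeats a vertex. The cells at $w$ are, for $b=1,\dots,q$ in order, the triangle $\{c(b-1),w,\pi_b(w)\}$, the hexagon $H_{a,b}$ containing $w$, and the triangle $\{\pi_b^{-1}(w),w,c(b)\}$. Once the hexagons are triangulated, the link of $w$ is therefore a path from $c(0)$ to $c(q)$. So we have a simplicial surface with every vertex on its boundary, and it is clearly connected. It is oriented by the cyclic orders of the hexagons together with the orders $(c_v,v_b,v_{b-1})$.
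\end{proof}

The next step is to stack many copies of this surface and cap both ends, so that the cost of the caps is negligible. This idea is due to Eppstein, Kuperberg and Ziegler \cite{EKZ}; see also \cite{PZ}. We must in addition keep every vertex on the boundary.

\begin{theorem}\label{thm:omega}
There are a $3$-ball $\Omega$ without interior vertices and a $3$-sphere $S$ such that $\mu(\Omega)$ and $\mu(S)$ are both less than $2-\frac1{150}$.
\end{theorem}

\begin{proof}
Take the surface of Lemma~\ref{lem:surface}, and label the vertices of each hexagon $1,\dots,6$ in cyclic order. Let $K$, $K'$ and $P$ be the complexes obtained by replacing every hexagon by $\Upsilon$, $\Upsilon'$ and $\Sigma$, respectively. The copies of $\Sigma$ in $P$ meet one another only in vertices, and $P$ contains the surfaces $K$ and $K'$.

\emph{Stacking.} Fix $M\ge1$ and a total order on the vertices of $P$. For $0\le j\le 2M+1$, a subscript $j$ now denotes a copy at \emph{level} $j$. Triangulate $K\times[j,j+1]$ and $K'\times[j,j+1]$ by placing over each triangle $a<b<c$ the tetrahedra
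\begin{equation}\label{eq:prism}
a_jb_jc_jc_{j+1},\qquad a_jb_jb_{j+1}c_{j+1},\qquad a_ja_{j+1}b_{j+1}c_{j+1}.
\end{equation}
Let $X$ be the union of the complexes
\[
K'\times[0,1],\ \ P_1,\ \ K\times[1,2],\ \ P_2,\ \ K'\times[2,3],\ \ \dots,\ \ P_{2M},\ \ K'\times[2M,2M+1].
\]
Add them in this order. Each $P_j$ attaches a ball along every hexagon of the current top surface, changing that surface from $K'$ to $K$ or back. Each prism attaches a collar to the top surface. Hence $X$ triangulates $K'\times[0,1]$, with levels $0$ and $2M+1$ as its ends. All vertices lie in $\partial X$, because all vertices of the surface lie on its boundary.

\emph{Capping.} By the classification of surfaces, $K'$ is a disc with bands attached, some in interlocked pairs and the rest singly. Close up the core of each band through the disc, in such a way that only curves from an interlocked pair meet. The curves then split into two families of disjoint curves. Draw one family in each end of $X$. Now $X$ is a $3$-ball with a $1$-handle for each band, and each curve runs once over its own handle and misses the others. By handle cancellation \cite[Chapter 6]{RS}, attaching $2$-handles along all the curves gives a $3$-ball.

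To do this simplicially, subdivide the two ends so that the curves are subcomplexes, and then subdivide the ends barycentrically twice. The triangles meeting a curve form an annulus whose only interior vertices are on the curve. The half $A$ on one side of the curve is an annulus without interior vertices, and the annuli for different curves are disjoint. Each end is an induced subcomplex of $X$, so its subdivision extends to the adjacent prism by taking joins, with no further vertices.

For each $A$, choose a boundary circle $C$ and new vertices $p,p'$, and add the $3$-ball $p\star(A\cup(p'\star C))$. It meets the rest of the complex exactly in $A$, so it is a $2$-handle. Its vertices lie on its boundary, and the only faces that leave the boundary in the gluing are the interior faces of $A$. We obtain a $3$-ball $\Omega$ without interior vertices. Let $S=\Omega\cup(z\star\partial\Omega)$, where $z$ is a new vertex.

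\emph{Blocks.} Mark the edges $v_jv_{j+1}$ for odd $j<2M$. They are disjoint, so there are fewer of them than vertices. For each such $j$ and each hexagon, let
\[
G=\Sigma_j\cup(\Upsilon\times[j,j+1])\cup\Sigma_{j+1}.
\]
By (P2) this is a $3$-ball. Its boundary consists of $\Upsilon'_j$, $\Upsilon'_{j+1}$ and the side walls of the prism, and contains all its vertices. A tetrahedron of $\Sigma_j$ or $\Sigma_{j+1}$ has at most one triangle in $\partial G$, by Example~\ref{ex:sigma}. In a tetrahedron \eqref{eq:prism}, only the two triangles containing its marked edge can lie in a side wall. So $G$ is a block, and no two of these blocks share a tetrahedron.

\emph{Counting.} There are $N=q^2M$ blocks. Each prism has $30q^2$ tetrahedra, each $P_j$ has $5q^2$, and the caps can be chosen independently of $M$. For fixed $q$, the ball $\Omega$ therefore has $n=24qM+O(1)$ vertices and $m=70q^2M+O(1)$ tetrahedra. The sphere $S$ has $n+1$ vertices and $m+2n-4$ tetrahedra. As $M\to\infty$, the quantity subtracted from $2$ in Theorem~\ref{thm:blocks} tends to
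\[
\frac{q-120}{140q}\quad\text{for }\Omega,\qquad\qquad\frac{q-120}{140q+96}\quad\text{for }S.
\]
Both limits exceed $\frac1{150}$ for the prime $q=2003$.
\end{proof}

\begin{theorem}\label{thm:arbitrary}
Let $k\ge2$.
\begin{enumerate}
\item For $k<d<2k$ there is a $k$-fold acyclic $d$-ball in which every decomposition has an interval of rank less than $k$.
\item There is a $k$-fold acyclic ball in which every decomposition has an interval of rank less than $k-k/450$.
\end{enumerate}
In both parts the acyclicity holds over every field.
\end{theorem}

\begin{proof}
The ball $\Omega$ is $2$-fold acyclic, and points and paths are $1$-fold acyclic balls. We use (P4) and Lemma~\ref{lem:mu} throughout. A point has $\mu\le1$, and a path with $L$ edges has $\mu\le1+1/L$.

For (1), join $\Omega$ with $2k-1-d$ single points and $d-k-1$ paths, each with $150k$ edges. There are $k-2$ factors besides $\Omega$. The result is a $k$-fold acyclic $d$-ball with
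\[
\mu<2-\frac1{150}+(k-2)+\frac{k-2}{150k}<k.
\]
For (2), join $p=\lfloor k/2\rfloor$ copies of $\Omega$, together with one point if $k$ is odd. This is a $k$-fold acyclic ball with $\mu<k-p/150$, and $p\ge k/3$.
\end{proof}

\section{Partitionability}\label{sec:part}

\begin{theorem}\label{thm:spheres}
For every $d\ge3$ there are a non-partitionable $d$-ball and a non-partitionable $d$-sphere.
\end{theorem}

\begin{proof}
Both $\Omega$ and $S$ satisfy $\mu<2\le f_2/f_3$. The ratio of ridges to facets is additive under joins, while $\mu$ is subadditive and never exceeds this ratio. Hence the strict inequality $\mu<f_{d-1}/f_d$ holds for the iterated cones over $\Omega$ and the iterated suspensions of $S$. Apply Lemma~\ref{lem:mu}(2).
\end{proof}

The Stanley depth of the face ring $\Bbbk[\Delta]$ equals the largest $s$ such that $\Delta$ has a decomposition whose tops all have at least $s$ vertices \cite{HJY,HVZ}. For the counterexample of \cite{DGKM} it is one less than the depth. Katth\"an conjectured that $\sdepth\ge\depth-1$ for every quotient of a polynomial ring by a monomial ideal; see \cite{Ka} and \cite[Section 3.2]{DGKM}. The averaging argument of Lemma~\ref{lem:mu} disproves this as well.

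\begin{proposition}\label{prop:sdepth}
Let $\Gamma$ be a pure non-partitionable complex with $\ell$ faces, whose facets have $D$ vertices. Every decomposition of the join of $p$ copies of $\Gamma$ has a top with at most $pD-p/\ell$ vertices.
\end{proposition}

\begin{proof}
For a face $(\sigma_1,\dots,\sigma_p)$ of the join, let $(\tau_1,\dots,\tau_p)$ be the top of its interval. Fix $i$ and all $\sigma_j$ with $j\ne i$. The intervals restrict to a decomposition of the $i$th copy of $\Gamma$, in which the interval containing $\sigma_i$ has top $\tau_i$. Since $\Gamma$ is not partitionable, $|\tau_i|\le D-1$ for at least one of the $\ell$ choices of $\sigma_i$. So the average of $|\tau_i|$ over all faces of the join is at most $D-1/\ell$. Now sum over $i$.
\end{proof}

Proposition~\ref{prop:sdepth} already refutes Katth\"an's conjecture when applied to the complex of \cite{DGKM}. Applied to $S$ it gives more. The join of $p$ copies of $S$ is a sphere, so its face ring is Gorenstein of depth $4p$ \cite[Section II.5]{St96}.

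\begin{corollary}
Over every field, the difference $\depth\Bbbk[\Delta]-\sdepth\Bbbk[\Delta]$ is unbounded on Gorenstein face rings.
\end{corollary}

\section{Open Questions}\label{sec:open}

Theorem~\ref{thm:closed} is sharp, but our results on arbitrary decompositions leave a gap. Let $r(k)$ be the largest $r$ such that every $k$-fold acyclic complex has a rank $r$ decomposition. For $k\ge2$ we know only that $1\le r(k)<k-k/450$, and we have not optimized the constant.

\begin{question}
Is $r(k)\ge2$ for some $k$? Does $r(k)$ grow linearly?
\end{question}

Theorem~\ref{thm:arbitrary} also leaves out balls whose dimension is large compared with their acyclicity.

\begin{question}
For $k\ge2$ and $d\ge2k$, is there a $k$-fold acyclic $d$-ball with no rank $k$ decomposition?
\end{question}

Finally, $\Delta_9$ is small, while $\Omega$ and $S$ are very large.

\begin{question}
Is there a counterexample to Conjecture~\ref{conj} with fewer than nine vertices? How few vertices can a non-partitionable $3$-sphere have?
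\end{question}

\end{document}
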